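\documentclass{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\kA}{\mathcal{A}}
\newcommand{\kB}{\mathcal{B}}
\newcommand{\kE}{\mathcal{E}}
\newcommand{\kF}{\mathcal{F}}
\newcommand{\kG}{\mathcal{G}}
\newcommand{\kH}{\mathcal{H}}
\newcommand{\kI}{\mathcal{I}}
\newcommand{\kR}{\mathcal{R}}
\newcommand{\pk}{\mathfrak{a}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\title[Windings and the maximum of the domino height function]{Windings of loop-erased random walks and the maximum of the domino height function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a tight error, the largest winding of a branch of the uniform spanning tree in a square. It follows that the highest point of a uniform domino tiling of the $2N\times 2N$ board has height $\frac{4\sqrt2}{\pi}(\ln N-\frac38\ln\ln N)$, again up to a tight error.
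\end{abstract}
\keywords{loop-erased random walk, winding, domino tiling, log-correlated field}
\subjclass[2020]{60G70; 82B20; 60J67}
\maketitle

\section{Introduction}

Height functions of domino tilings go back to Thurston \cite{Th}, and they are one of the basic models of a random surface. Color the cells of a board like a chessboard. Along an edge with a black cell on its left, the height rises by $1$ if no domino crosses the edge, and falls by $3$ otherwise. Kenyon \cite{Ke} proved that, for suitable boundary conditions, the height function of a uniform tiling converges to the Gaussian free field. This paper is about its maximum. Convergence to the free field does not determine the maximum, which depends on large deviations at every scale between one cell and the whole board.

Consider first the discrete Gaussian free field in a box of side $N$, with variance $g\ln N+O(1)$ at the center. Bolthausen, Deuschel and Giacomin \cite{BDG} found the leading order of its maximum. Bramson and Zeitouni \cite{BZ} showed that the maximum is tight around
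\begin{equation}\label{eq:gff}
2\sqrt g\,\ln N-\tfrac34\sqrt g\,\ln\ln N .
\end{equation}
Other surfaces which scale to the free field are expected to behave in the same way, and Belius and Wu \cite{BW} confirmed the leading term for Ginzburg--Landau fields. For tilings, the estimates we know of are upper bounds: $N^\epsilon$ for domino tilings of a square \cite{LT}, and $(\ln N)^{1+\epsilon}$ for lozenge tilings with planar boundary values \cite{CMT}. We are not aware of an earlier determination even of the leading constant.

We will establish \eqref{eq:gff} for dominoes by studying windings. Let $D=(0,N)^2$, and consider the uniform spanning tree of $\Z^2\cap\overline D$ with wired boundary. For a vertex $z\in D$, let $\gamma_z$ be the branch from $\partial D$ to $z$; it is a reversed loop-erased random walk. Let $W(z)$ be its winding about $z$, that is, the increment of a continuous argument of $\gamma_z-z$. The typical winding of one branch was studied by Schramm \cite{Sc}, and Berestycki, Laslier and Ray \cite{BLR} obtained the free field directly from these windings, on a large class of graphs. Our main result is the following.

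\begin{theo}\label{thm:main}
Let $m_N=2\sqrt2\,(\ln N-\frac38\ln\ln N)$. Then the sequence
$$\max_z W(z)-m_N,\qquad N\ge 3,$$
is tight.
\end{theo}

Under Temperley's bijection, windings become heights, and we get \eqref{eq:gff} with $g=8/\pi^2$.

\begin{theo}\label{thm:domino}
Let $h_N$ be the height function of a uniform domino tiling of the $2N\times2N$ board, normalized to vanish at a boundary vertex. Then the sequence
$$\max h_N-\frac{4\sqrt2}{\pi}\Bigl(\ln N-\frac38\ln\ln N\Bigr)$$
is tight. The same holds for the $(2N-1)\times(2N-1)$ board with a corner removed.
\end{theo}

The plan of the proof is taken from the work of Schapira and Young \cite{SY} on the total winding number of a simple random walk. They sort the windings about a point by their distance from it, transfer the distant ones to a Brownian motion by strong approximation, and use the lattice to bound the close ones. We do the same for loop-erased walks. Strong approximation was also used to study extremes in \cite{DPRZ}, for local times.

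Two further ingredients are needed here. The events which matter have probability about $N^{-2}$, far below the error probability of the known couplings, so we carry out the approximation after an exponential change of measure. Also, one branch may pass close to the end of another and dictate its winding. We show that excluding this costs only a constant factor. With these in hand, we can use the barrier method developed for branching processes by Bramson \cite{Br}, with a step-shaped barrier as in \cite{AS}.

Section~\ref{sec:prelims} collects notation and the results we quote, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}. In Section~\ref{sec:apps} we apply it to the odd board. Section~\ref{sec:ext} treats the even board and some other shapes.

\section{Preliminaries and notation}\label{sec:prelims}

We identify $\R^2$ with $\C$, call the points of $\Z^2$ vertices, and write $B(z,r)$ for a closed disc. Throughout,
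$$\lambda=\sqrt2,\qquad b_n=\frac{3}{2\lambda}\ln n,$$
so that $m_N=2\lambda n-b_n+O(1)$ if $n=\ln N+O(1)$. The positive constants $c,C$ may change from line to line. In a statement with a parameter $A$, they may depend on $A$.

A \emph{grid domain} is a bounded simply connected domain whose boundary is a union of lattice edges. We need two facts about simple random walk (see \cite{LL}). The potential kernel $\pk$ is discrete harmonic off $0$, and
$$\pk(x)=\tfrac2\pi\ln|x|+\kappa_0+O(|x|^{-2}).$$
Next, suppose that a connected union of edges crosses an annulus with radii $r\ge1$ and $Mr$. By \emph{Beurling's estimate}, a walk crosses the annulus, in either direction, without meeting this set with probability at most $CM^{-c_0}$. Here $c_0\in(0,1)$ is a constant.

A \emph{configuration} $(\Omega,z,a)$ consists of a grid domain, a vertex $z\in\Omega$, and a boundary vertex $a$, viewed as a prime end, at which a walk from $z$ can leave $\Omega$. Condition the walk to leave at $a$, and let $\gamma$ be its loop erasure, run from $a$ to $z$ along the edges. It has a Markov property \cite[Sec.~3]{LSW}: given an initial piece $\zeta$ ending at a vertex $a'$, the rest is the path of the configuration $(\Omega\setminus\zeta,z,a')$.

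Wilson's algorithm \cite{Wi} builds the wired uniform spanning tree as follows. Take the vertices in any order, run a walk from each until it meets the boundary or the current tree, and add its loop erasure. Thus, given its starting point $a$, the branch $\gamma_z$ is the path of $(D,z,a)$. Given $\gamma_z$, the rest of the tree is the wired tree of $D\setminus\gamma_z$. If the steps out of each vertex are read from an i.i.d.\ stack at that vertex, then the tree is a function of the stacks and does not depend on the order.

Given a configuration, let $f_t$ map the unit disc conformally onto $\Omega_t=\Omega\setminus\gamma[0,t]$, with $f_t(0)=z$ and $f_t'(0)>0$. Put $\ell=\ln f_0'(0)$, and parametrize $\gamma$ so that $f'_t(0)=e^{\ell-t}$. By Koebe's theorem,
\begin{equation}\label{eq:koebe}
\tfrac14e^{\ell-t}\le\dist(z,\partial\Omega_t)\le e^{\ell-t}.
\end{equation}
Write $\gamma(t)=f_t(e^{i\theta_t})$ with $\theta$ continuous, and let $U_t=\theta_t-\theta_0$ be the driving function. We use the key estimate of Lawler, Schramm and Werner, with the polynomial rate due to Bene\v s, Johansson Viklund and Kozdron.

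\begin{theo}[{\cite[Prop.~3.4]{LSW}, \cite[Sec.~5]{BJK}}]\label{thm:lsw}
There are $\alpha,r_0,C>0$ such that the following holds for every configuration with $r=\dist(z,\partial\Omega)\ge r_0$. Let $\delta=r^{-\alpha}$, and let $\tau$ be the first time $t$ at which $\gamma(t)$ is a vertex and $\max(|U_t|,\sqrt t)\ge\delta$. Then $\tau\le2\delta^2$, $\sup_{t\le\tau}|U_t|\le2\delta$, and
$$|\E[U_\tau]|\le C\delta^3,\qquad|\E[U_\tau^2]-2\E[\tau]|\le C\delta^3.$$
\end{theo}

Fix a large constant $r_*\ge 8r_0$. To pass from $U$ to windings, as in \cite{Sc}, define the \emph{twist} $\omega_t$ to be the value at $\xi=e^{i\theta_t}$ of $\im\ln((f_t(\xi)-z)/\xi)$, using the branch which vanishes at $\xi=0$. This is the winding about $z$ of the hyperbolic geodesic of $\Omega_t$ from $z$ to $\gamma(t)$. Since $\theta_t+\omega_t$ is a continuous argument of $\gamma(t)-z$,
\begin{equation}\label{eq:twist}
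\text{the winding of $\gamma[0,t]$ about $z$ equals }U_t+\omega_t-\omega_0.
\end{equation}

\begin{lem}\label{lem:twist}
Let $\Delta$ be a closed disc with $B(z,r_*)\subset\Delta\subset\Omega$. The twist is $O(1)$ when $\gamma$ first hits $\Delta$, and also at the next vertex of $\gamma$. If $\Omega=D$, then $\omega_0=O(1)$.
\end{lem}
\begin{proof}
At the hitting time $\sigma$, there is an open disc $\Delta'\subset\Omega_\sigma$ with both $z$ and $\gamma(\sigma)$ on its boundary. Euclidean discs in a simply connected domain are hyperbolically convex \cite{Jo}. So the geodesic lies in $\overline{\Delta'}$, and $|\omega_\sigma|\le\pi$. Along one edge, both $U$ and the winding change by $O(1)$, and hence so does the twist.

If $\Omega=D$, the same argument bounds the twist at a boundary point nearest to $z$. Arcs of $\partial D$ wind by $O(1)$ about $z$, so the twist varies by $O(1)$ along $\partial D$.
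\end{proof}

Finally, let $\beta$ be a real Brownian motion with $\beta_0=0$ and variance $2t$. We quote two ballot estimates (see \cite{Br} and \cite[Sec.~3]{Ma}). For $y\ge0$,
\begin{equation}\label{eq:ballot}
\pp[\beta_j\ge-y-Aj^{1/4}\text{ for }j=1,\dots,k]\le C(1+y)k^{-1/2}.
\end{equation}
If $y$ is a large constant, a bridge of length $n\ge1$ from $0$ to $0$ stays above $2\min(t,n-t)^{1/4}-y$ with probability at least $c/n$.

We will observe $\beta$ at times known only up to a bounded error. So fix an integer $A\ge1$, and let $\overline\beta_j$ and $\underline\beta_j$ be the maximum and minimum of $\beta$ on $[j-A,j+A]\cap\R_+$. Let $\kB(k,y,h,v)$ be the event that
$$\overline\beta_j\ge-y\ \ (1\le j\le\tfrac k3),\qquad
\overline\beta_j\ge h-v-A(k-j)^{1/4}\ \ (\tfrac{2k}3\le j<k),\qquad
\underline\beta_k\le h+v.$$

\begin{lem}\label{lem:gauss}\
\begin{enumerate}
\item[(i)] For $k\ge1$, $y,v\ge0$ and $h\in\R$, we have
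$$\pp[\kB(k,y,h,v)]\le C(1+y)(1+v)^2k^{-3/2}.$$
\item[(ii)] There is a $y_0$ such that, for large $n$, the following event $\kA$ has probability at least $cn^{-3/2}$:
\begin{gather*}
\beta_t\ge b_n1_{\{t\ge n/3\}}+\min(t,n-t)^{1/4}-y_0\quad\text{for }0\le t\le n,\\
|\beta_t-b_n|\le y_0\quad\text{for }|t-n|\le A.
\end{gather*}
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $k$ is large. First, \eqref{eq:ballot} remains true with $\overline\beta_j$ in place of $\beta_j$. Indeed, the event $\overline\beta_j-\underline\beta_j>j^{1/4}$ has probability at most $Ce^{-c\sqrt j}$. Let $J$ be the last $j\le k$ for which it occurs, or $0$ if there is none. The case $J>k/2$ is negligible. If $J=j\le k/2$, then $\beta_i\ge-y-(A+1)i^{1/4}$ for $j<i\le k$. Apply \eqref{eq:ballot} after time $j+A$, and then the Cauchy--Schwarz inequality. The resulting bound $C(1+y+j)e^{-c\sqrt j}k^{-1/2}$ is summable in $j$.

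Now let $k_1=k-A-1$, and let $V$ be the oscillation of $\beta$ on $[k_1,k+A]$. On $\kB(k,y,h,v)$, the conditions at $k-1$ and $k$ give $|\beta_{k_1}-h|\le v+A+V$. So the reversed motion $\beta'_t=\beta_{k_1-t}-\beta_{k_1}$ satisfies
$$\overline{\beta'}_j\ge-C(1+v+V)-Aj^{1/4}\quad\text{for }1\le j\le k/4.$$
Given $V$, this has probability at most $C(1+v+V)k^{-1/2}$. The condition for $j\le k/3$ is independent of it and has probability at most $C(1+y)k^{-1/2}$. Given all this, the increment over the remaining time interval, of length at least $ck$, must fall in a window of length $2(v+A+V)$. Multiplying the three bounds and averaging over $V$ gives (i).

For (ii), let $n'=n-A$. Require that $\beta_{n'}\in[b_n,b_n+1]$, that the bridge $\beta_t-t\beta_{n'}/n'$ stay above $2\min(t,n'-t)^{1/4}-y$, and that $\beta$ move by at most $1$ on $[n',n+A]$. These events are independent, with probabilities at least $cn^{-1/2}$, $c/n$ and $c$. They imply $\kA$, because $b_n(1-t/n')\le\min(t,n'-t)^{1/4}$ for $n/3\le t\le n'$ when $n$ is large.
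\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The theorem is the combination of two tail bounds.

\begin{prop}[Upper tail]\label{prop:upper}
For $N\ge3$ and $y\ge0$,
$$\pp\bigl[\max_zW(z)\ge m_N+y\bigr]\le C(1+y)e^{-\lambda y}.$$
\end{prop}

\begin{prop}[Lower tail]\label{prop:lower}
For every $\epsilon>0$ there is a $y$ such that, for all large $N$,
$$\pp\bigl[\max_zW(z)\ge m_N-y\bigr]\ge1-\epsilon.$$
\end{prop}

\subsection{Sketch of proof}

All branches which enter a disc have wound by the same amount on arrival, up to a constant, because they cannot cross. The windings made after reaching a disc of bounded radius are bounded, because of the lattice. So $W$ can be read from a tree of nested discs, with about $e^{2k}$ discs of radius $Ne^{-k}$ (Sec.~\ref{sec:decomp}).

Along one line of descent, the winding is close to a Brownian motion with variance $2k$. At a highest point it should grow at speed $2\lambda$. We tilt the law of the branch to make this speed typical, and prove a strong approximation under the new law. The errors are summable over the scales, so the Brownian ballot estimates survive with the loss of a constant (Sec.~\ref{sec:large}). A union bound then gives the upper tail (Sec.~\ref{sec:upper}).

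For the lower tail we count high points which are \emph{isolated}, in the sense that branches to distant points do not come near them. If $w$ is isolated, the slit domain $D\setminus\gamma_z$ contains a disc about $w$ of radius not much less than $|z-w|$. Our estimate for one branch holds in every grid domain, so it then also bounds the second moment (Secs.~\ref{sec:isol} and \ref{sec:lower}).

\subsection{Decomposing the winding}\label{sec:decomp}

If $x$ is a vertex and $\Delta=B(x,r)\subset D$, let $\Theta(\Delta)$ be the winding of $\gamma_x$ about $x$ up to its first visit to $\Delta$. If $\Delta\not\subset D$, set $\Theta(\Delta)=0$.

\begin{lem}\label{lem:top}
Let $z\in D$ be a vertex in the interior of $\Delta=B(x,r)$.
\begin{enumerate}
\item[(i)] If $\Delta\subset D$, the winding of $\gamma_z$ about $z$ up to its first visit to $\Delta$ is $\Theta(\Delta)+O(1)$.
\item[(ii)] In all cases, $|W(z)-\Theta(\Delta)|$ is bounded by a constant depending only on $r$.
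\end{enumerate}
\end{lem}
\begin{proof}
A piecewise smooth Jordan curve winds by at most $2\pi$ about any point. For (i), stop $\gamma_z$ and $\gamma_x$ when they hit $\Delta$. The stopped paths avoid the segment $[x,z]$, so moving the base point from $z$ to $x$ changes a winding by at most $2\pi$. Apart from a common initial piece, they are disjoint. If they differ, delete that piece and join their tips along $\partial\Delta$; if their starting points differ, join these along $\partial D$. The result is a Jordan curve, and the added arcs wind by $O(1)$. This proves (i).

For (ii), suppose first that $\Delta\subset D$. Since $\gamma_z$ is a simple lattice path, its remaining part consists of boundedly many segments in $\Delta$ and boundedly many excursions outside $\Delta$. A segment winds by at most $\pi$. An excursion closes up along $\partial\Delta$ to a Jordan curve, so it winds by at most $4\pi$.

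If $\Delta\not\subset D$, take a shortest segment from $z$ to $\partial D$. It has length at most $2r$, so it cuts $\gamma_z$ into boundedly many pieces. Each piece closes up along the segment and, for the first piece, along $\partial D$. Thus $W(z)$ is bounded.
\end{proof}

\subsection{Large windings}\label{sec:large}

Fix a configuration. Let $\tau_0=0$, and obtain $\tau_{p+1}$ from $\tau_p$ by applying Theorem~\ref{thm:lsw} to the configuration at time $\tau_p$. By \eqref{eq:koebe}, the corresponding parameter $\delta_p$ is comparable to $e^{-\alpha(\ell-\tau_p)}$. We stop at the first $\tau_p\ge\ell-\ln r_*$, which we call $T$. Taking $r_*$ large makes every $\delta_p$ small. Set
$$X_t=2\lambda(t\wedge T)-U_{t\wedge T}.$$
For an integer $i\ge0$, let $\hat\imath$ be the first $\tau_p\ge i$, or $T$ if there is none.

\begin{lem}[Tilted strong approximation]\label{lem:strong}
There is a law $\qq$ for $\gamma$ with the following properties. The constants do not depend on the configuration.
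\begin{enumerate}
\item[(i)] For every stopping time $\sigma\le T$, the density $d\qq/d\pp$ of $\gamma[0,\sigma]$ is within a constant factor of $e^{2\sigma-\lambda X_\sigma}$.
\item[(ii)] For every stopping time $\sigma$ and all $s,x\ge0$,
$$\qq\Bigl[\sup_{0\le t\le s}|X_{\sigma+t}-X_\sigma|\ge x\Bigm|\gamma[0,\sigma]\Bigr]\le Ce^{2s-x}.$$
\item[(iii)] Under $\qq$, one can couple $\gamma$ with $\beta$ as follows. Let $\kF_i$ be generated by $\gamma[0,\hat\imath]$ and $\beta[0,i]$. Given $\kF_i$, the process $\beta_{i+\cdot}-\beta_i$ is a Brownian motion, and $\gamma$ has law $\qq[\,\cdot\mid\gamma[0,\hat\imath]]$. With $\epsilon_i=Ce^{-c(\ell-i)}$, the event
$$F_i=\Bigl\{\sup_{i\le t\le i+1}|(X_t-X_i)-(\beta_t-\beta_i)|>\epsilon_i\Bigr\}$$
satisfies $\qq[F_i\mid\kF_i]\le\epsilon_i$.
\end{enumerate}
\end{lem}
\begin{proof}
Condition on $\gamma[0,\tau_p]$, and write $u_p=U_{\tau_{p+1}}-U_{\tau_p}$ and $s_p=\tau_{p+1}-\tau_p$. Since $u_p^2+s_p\ge\delta_p^2$, Theorem~\ref{thm:lsw} gives $\E[s_p]\ge\delta_p^2/4$. It also gives
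$$\E[e^{\lambda u_p-2s_p}]=1+\lambda\E[u_p]+\E[u_p^2-2s_p]+O(\delta_p^3)=1+O(\delta_p^3).$$
Hence there is a $\chi_p=O(\delta_p)$, determined by $\gamma[0,\tau_p]$, such that $e^{\lambda u_p-(2+\chi_p)s_p}$ has conditional mean $1$. Let $d\qq/d\pp$ be the product of these factors. On every path,
$$\sum_p|\chi_p|s_p\le C\int_0^\ell e^{-\alpha(\ell-t)}\,dt\le C.$$
This proves (i) at the times $\tau_p$. The general case follows because $t$ and $X_t$ change by $O(\delta_p)$ during a step.

Let $x_p=2\lambda s_p-u_p$ be the increment of $X$. The density of one step is $1+\lambda u_p+O(\delta_p^2)$. So, conditionally on the past,
\begin{equation}\label{eq:moments}
\E_\qq[x_p]=O(\delta_p^3),\qquad\E_\qq[x_p^2]=2\E_\qq[s_p]+O(\delta_p^3),\qquad\E_\qq[s_p]\ge\delta_p^2/5.
\end{equation}
In particular, $\E_\qq[e^{\pm x_p-2s_p}]=1-\E_\qq[s_p]+O(\delta_p^3)\le1$. Thus $e^{\pm X_{\tau_p}-2\tau_p}$ are supermartingales, and the maximal inequality gives (ii).

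We construct the coupling one block at a time. Given $\kF_i$, we couple the piece of $\gamma$ between $\hat\imath$ and $\widehat{i+1}$ with a new Brownian motion $\beta'$, and append $\beta'[0,1]$ to $\beta$. If $i+1>\ell-\ln r_*$, any coupling will do, since we can arrange that $\epsilon_i\ge1$. Otherwise, all the $\delta_p$ in the block are comparable to $\delta=e^{-\alpha(\ell-i)}$. The block lasts at most $2$ units of time, so by \eqref{eq:moments} its expected number of steps is $O(\delta^{-2})$.

Embed the conditionally centered increments $x_p-\E_\qq[x_p]$ successively in $\beta'$ by Skorokhod's theorem. After each one, sample the corresponding piece of $\gamma$ from its law given $x_p$. The embedding takes a time $s'_p$ with conditional moments
$$\E_\qq[s'_p]=\E_\qq[s_p]+O(\delta^3),\qquad\E_\qq[(s'_p)^2]=O(\delta^4).$$
The absolute values of the centering terms have a sum of mean $O(\delta)$. By Doob's inequality, the largest absolute partial sum of $s'_p-s_p$ also has mean $O(\delta)$. Both quantities are therefore at most $\delta^{1/2}$, except with probability $O(\delta^{1/2})$. The modulus of continuity of $\beta'$ now gives
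$$\sup_{0\le t\le1}|X_{i+t}-X_i-\beta'_t|\le C\delta^{1/5},$$
except with probability $O(\delta^{1/2})$. This proves (iii).
\end{proof}

We can now transfer the ballot estimate to windings.

\begin{lem}\label{lem:onepoint}
Let $(\Omega,z,a)$ be a configuration with $|\omega_0|\le A$. Let $\Omega\supset\Delta_1\supset\dots\supset\Delta_k\supset B(z,r_*)$, where the $\Delta_j$ are closed discs with
$$B(z,e^{\ell-j-A})\subset\Delta_j\subset B(z,e^{\ell-j+A}).$$
Let $Y_j$ be $2\lambda j$ minus the winding of $\gamma$ about $z$ up to its first visit to $\Delta_j$. For $y\ge0$ and $h\in\R$, the event
$$Y_j\ge-y\ \ (1\le j<k),\qquad Y_j\ge h-A(k-j)^{1/4}\ \ (\tfrac k2\le j<k),\qquad Y_k\le h$$
has $\pp$-probability at most $C(1+y)k^{-3/2}e^{\lambda h-2k}$.
\end{lem}
\begin{proof}
Call the event $\kE$, and let $\sigma_j$ be the hitting time of $\Delta_j$. Enlarge $A$ to a suitable integer. By \eqref{eq:koebe}, \eqref{eq:twist} and Lemma~\ref{lem:twist},
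\begin{equation}\label{eq:YX}
\sigma_j\le T,\qquad|\sigma_j-j|\le A,\qquad Y_j=X_{\sigma_j}+O(1).
\end{equation}
By Lemma~\ref{lem:strong}~(i), it suffices to prove that $\qq[\kE]\le C(1+y)k^{-3/2}$. We may assume that $k$ is large.

Let $I$ be the first index $i$ for which $F_i$ occurs. Since $k\le\ell+A$, we have $|X_t-\beta_t|\le C$ for $t\le\min(I,k+A)$. If $I\ge k+A$, then $\kE$ implies $\kB(k,y+C,h,C)$, and Lemma~\ref{lem:gauss} applies. The event $I\le3k/4+A$ has probability at most $Ce^{-ck}$.

In the remaining case $I=i=k-m+A$, with $1\le m<k/4$. Let
$$V=\sup_{i\le t\le k+A}|X_t-X_i|.$$
If $\kE$ holds and $\lfloor V\rfloor=q$, then $\beta\le h+q+C$ at time $\min(\sigma_k,i)$, which is within $A$ of $k-m$. It follows that $\kB(k-m,y+C,h,C(m+q))$ holds. This last event belongs to $\kF_i$, and Lemma~\ref{lem:strong} gives
$$\qq[F_i,\ V\ge q\mid\kF_i]\le C\min(e^{-cm},e^{2m-q}).$$
So the remaining case contributes at most
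$$C(1+y)k^{-3/2}\sum_{m\ge1}\sum_{q\ge0}(m+q)^2\min(e^{-cm},e^{2m-q}).$$
Splitting at $q=4m$ shows that the sum converges.
\end{proof}

\subsection{The upper tail}\label{sec:upper}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
We may assume that $N$ is large. Let $r_k=Ne^{-k}$, and let $n$ be the largest integer with $r_n\ge100r_*$. For $0\le k\le n$, choose a maximal $r_k/10$-separated set of vertices of $D$. The discs of radius $r_k$ about these vertices form \emph{generation $k$}, and there are at most $Ce^{2k}$ of them. Give each disc of generation $k\ge1$ a parent in generation $k-1$ whose center is nearest to its own. A disc then lies in the concentric half of each of its ancestors.

For $\Delta$ in generation $k$, put
$$Z(\Delta)=2\lambda k-\Theta(\Delta),\qquad\phi_k=\max\bigl(0,\,b_n-3\ln(1+n-k)\bigr)-y.$$
Call $\Delta$ \emph{bad} if $Z(\Delta)<\phi_k$. If no disc is bad, Lemma~\ref{lem:top}~(ii) gives $\max W\le m_N+y+C$. A disc which is not contained in $D$ is never bad, since $2\lambda k\ge\phi_k$. This covers generation $0$.

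Fix $\Delta=B(x,r_k)\subset D$ in generation $k$. We bound the probability that it is bad and has no bad ancestor. Let $i<k$ be the last generation in which its ancestor is not contained in $D$, so that $\dist(x,\partial D)$ is comparable to $r_i$. Apply Lemma~\ref{lem:onepoint} to $\gamma_x$, given its starting point, and to the $k-i$ later discs in the line of $\Delta$. By Lemma~\ref{lem:top}~(i), the variables $Y$ equal $Z-2\lambda i+O(1)$. Also, for $j\le k$,
$$\phi_j\ge-y\quad\text{and}\quad\phi_j\ge\phi_k-3\ln(1+k-j).$$
So the probability is at most
$$C(1+y+i)(k-i)^{-3/2}e^{\lambda(\phi_k-2\lambda i)-2(k-i)}\le C(1+y)k^{-3/2}e^{\lambda\phi_k-2k}.$$
Here we used $k\le(1+i)(k-i)$ and a spare factor $e^{-2i}$. Summing over all discs, some disc is bad with probability at most
$$C(1+y)e^{-\lambda y}\sum_{k=1}^nk^{-3/2}\Bigl(1+\frac{n^{3/2}}{(1+n-k)^{3\lambda}}\Bigr)\le C(1+y)e^{-\lambda y}.$$
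Shifting $y$ by a constant finishes the proof.
\end{proof}

\subsection{Isolating a point}\label{sec:isol}

A branch to a distant point can come near $z$ either along its common part with $\gamma_z$ or after leaving it. The next two lemmas deal with these cases. The first is related to a separation estimate of Masson \cite{Mas}.

\begin{lem}\label{lem:return}
Let $(\Omega,z,a)$ be a configuration in which $a$ is the tip of a slit and $r=|a-z|\ge r_*$. Suppose that $a$ minimizes $\pk(\cdot-z)$ among the vertices outside $\Omega$. Then for $M\ge1$,
$$\pp[\gamma\not\subset B(z,Mr)]\le CM^{-c}.$$
\end{lem}
\begin{proof}
We may assume that $M$ is large. Start a walk at $a$, and kill it at its next visit to the complement of $\Omega$. Let $p_{\rm in}$ and $p_{\rm out}$ be the probabilities that it leaves the annulus $r/2<|v-z|<2r$ alive, through the inner and the outer side respectively. Until then, $\pk(\cdot-z)-\pk(a-z)$ is a martingale starting from $0$. Its final value is nonnegative if the walk is killed, at least $c$ on the outer side, and at least $-C$ on the inner side. Optional stopping gives $p_{\rm out}\le Cp_{\rm in}$.

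Let $G$ be the discrete Green function of $\Omega$ with pole $z$. All vertices of $B(z,r-C)$ lie in $\Omega$, so $G\ge c$ on $B(z,r/2)$. A walk starting at distance about $2r$ from $z$ makes $O(1)$ visits to $z$ on average before leaving $B(z,Cr)$. By Beurling's estimate, it has been killed by then with probability at least $1/2$. Hence $G\le C$ at that distance. A second use of Beurling's estimate gives $G\le CM^{-c}$ outside $B(z,Mr)$.

Give each path from $a$ to $z$ through $\Omega$ the weight $4^{-\text{length}}$. The total weight is at least $cp_{\rm in}$. The paths which leave $B(z,Mr)$ have weight at most $C(p_{\rm in}+p_{\rm out})M^{-c}$. The normalized weights are the law of the reversed conditioned walk, whose trace contains $\gamma$.
\end{proof}

The second lemma is a version of Schramm's finiteness argument \cite{Sc}; see also \cite{BLR}.

\begin{lem}\label{lem:annulus}
Let $\Omega$ be a grid domain, let $r,M\ge1$, and suppose that $\dist(x,\C\setminus\Omega)\le r$. There is a list of vertices of $\Omega$, containing all those within distance $1$ of $\partial B(x,Mr)$, with the following property. If Wilson's algorithm begins with this list, then with probability at least $1-CM^{-c}$ all the walks from the list stay in $\{r<|v-x|<M^2r\}$.
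\end{lem}
\begin{proof}
We may assume that $M$ is large. Let $s=Mr$, and let $V_k$ be the set of points within $1+s/(2k)$ of $\partial B(x,s)$. Choose $k_0$ with $4^{k_0}$ comparable to $M^{c_0/2}$. For $k=k_0,k_0+1,\dots$, list a maximal $2^{-k}s$-separated set of vertices of $\Omega\cap V_k$. Stop after the first $k$ with $2^{-k}s<1$. Stage $k$ has at most $C4^k$ vertices.

By Beurling's estimate, some walk of the first stage leaves the annulus with probability at most $C4^{k_0}M^{-c_0}$. After stage $k$, each vertex of $\Omega\cap V_k$ is within $2^{-k}s$ of the tree. A walk in $V_k$ then has probability at least $1/2$ of stopping before it moves by $C2^{-k}s$. So a walk of stage $k+1$ leaves $V_k$ with probability at most $C\exp(-c2^k/k^2)$. Summing over the walks and the stages proves the lemma.
\end{proof}

On this event, a path of the tree which starts outside $B(x,M^2r)$ and runs to $\partial\Omega$ avoids $B(x,r)$. Indeed, it would first meet the list, and from there on it stays in the annulus.

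\subsection{The lower tail}\label{sec:lower}

Let $\rho$ be large, and let $x_0\in D$ be at distance $2\rho$ from $\partial D$. Let $\Lambda$ be the set of vertices of $B(x_0,\rho)$. For a large integer constant $K$, we now set
$$n=\lfloor\ln\rho\rfloor-K,\qquad r_j=\rho e^{-j},\qquad d_j=\min(j,|n-j|),\qquad g_j=K+d_j^{1/8}.$$
Note that $r_je^{g_j}$ is nonincreasing in $j$. For $z\in\Lambda$, put $Y_j^z=2\lambda j-\Theta(B(z,r_j))$. With $y_1$ another constant, define the following events, in which $j$ ranges over $1,\dots,n$:
\begin{align*}
\kH(z)&=\{Y^z_j\ge b_n1_{\{j\ge n/2\}}+d_j^{1/4}-y_1\text{ for all }j,\text{ and }Y_n^z\le b_n+y_1\},\\
\kR(z)&=\{\text{for all $j$, after hitting $B(z,r_j)$, $\gamma_z$ stays in }B(z,r_je^{g_j})\},\\
\kI(z)&=\{\text{for all $j$, no $\gamma_w$ with $|w-z|>r_je^{2g_j}$ meets }B(z,r_j)\}.
\end{align*}
Let $\kG(z)=\kH(z)\cap\kI(z)$ be the event that $z$ is high and isolated.

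\begin{lem}\label{lem:first}
One can choose $K$ and $y_1$ so that, for large $\rho$ and all $z\in\Lambda$,
$$ce^{-2n}\le\pp[\kG(z)]\le\pp[\kH(z)]\le Ce^{-2n}.$$
\end{lem}
\begin{proof}
The upper bound follows from Lemma~\ref{lem:onepoint}, since $e^{\lambda b_n}=n^{3/2}$. For the lower bound, condition on the starting point of $\gamma=\gamma_z$ and use the coupling of Lemma~\ref{lem:strong}. Here $\ell=n+K+O(1)$. The constants below do not depend on $K$.

For $1\le j\le n+1$, let $\eta_j$ be the first time that $\gamma$ is at a vertex $v$ with $\pk(v-z)\le\frac2\pi\ln(2r_j)+\kappa_0$. Then $|v-z|=2r_j+O(1)$, and Lemma~\ref{lem:return} applies at time $\eta_j$. For $j\le n$ and $K$ large, the hitting time $\sigma_j$ of $B(z,r_j)$ satisfies $\eta_j\le\sigma_j\le\eta_{j+1}\le T$. By \eqref{eq:koebe}, there is an absolute integer $A$ such that $\eta_j$ and $\sigma_j$ are within $A-1$ of $j$.

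For $j\le n$, let $E_j$ be the event that $\gamma[\eta_j,\eta_{j+1}]$ leaves $B(z,r_je^{g_j})$. Split according to whether $X$ moves by more than $x$ during this time. Lemmas \ref{lem:strong} and \ref{lem:return} give
$$\qq[E_j\mid\gamma[0,\eta_j]]\le Ce^{-x}+Ce^{\lambda x}e^{-cg_j}.$$
Take $x$ to be a small multiple of $g_j$. With $i=\max(j-A,0)$, we obtain
$$\qq[E_j\mid\kF_i]\le Ce^{-cg_j},\qquad E_j\in\kF_{i+2A}.$$

Let $\kA$ be the event of Lemma~\ref{lem:gauss}~(ii). We claim that if $0\le i\le n+A$, $E\in\kF_{i+2A}$ and $\qq[E\mid\kF_i]\le p$, then
\begin{equation}\label{eq:rare}
\qq[\kA\cap E]\le Cp^{1/2}(1+d_i)^2n^{-3/2}.
\end{equation}
This is immediate if $n/10<i<9n/10$. If $i\le n/10$, put $i'=i+2A$. On $\kA$, the motion $\beta_{i'+\cdot}-\beta_{i'}$ satisfies $\kB(n-i',y_0+|\beta_{i'}|,b_n-\beta_{i'},y_0)$. So the left side of \eqref{eq:rare} is at most $Cn^{-3/2}\E_\qq[1_E(1+|\beta_{i'}|)]$, and the Cauchy--Schwarz inequality gives the claim.

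If $i\ge9n/10$, we use only the bound on the conditional probability, so we may assume that $i\le n$. When $\kA$ holds and $\lceil|\beta_n-\beta_i|\rceil=q$, the $\kF_i$-measurable event $\kB(i-A,y_0,b_n,y_0+q)$ holds. By the conditional Cauchy--Schwarz inequality, the left side of \eqref{eq:rare} is at most
$$Cn^{-3/2}p^{1/2}\sum_{q\ge0}(1+q)^2\,\qq\bigl[|\beta_n-\beta_i|\ge q-1\bigr]^{1/2}.$$
The sum is at most $C(1+d_i)^2$, which proves the claim.

Apply \eqref{eq:rare} to the events $F_i$, $0\le i<n+A$, and $E_j$, $1\le j\le n$. The bounds add up to at most $Ce^{-cK}n^{-3/2}$. So for large $K$, with $\qq$-probability at least $cn^{-3/2}$, the event $\kA$ occurs and none of these events does. In that case $|X-\beta|\le C$ on $[0,n+A]$. Then \eqref{eq:YX} shows that $\kH(z)$ holds for a suitable $y_1$, and also $X_{\eta_{n+1}}\ge b_n-C$. Lemma~\ref{lem:strong}~(i), at time $\eta_{n+1}$, gives
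$$\pp[\kH(z)\cap E_1^c\cap\dots\cap E_n^c]\ge cn^{-3/2}e^{\lambda b_n-2n}=ce^{-2n}.$$
By Lemma~\ref{lem:return}, the path stays in $B(z,r_ne^K)$ after $\eta_{n+1}$ with conditional probability at least $1/2$. Hence $\pp[\kH(z)\cap\kR(z)]\ge ce^{-2n}$.

Finally, condition on $\gamma_z$ and suppose that $\kR(z)$ holds. For each $j$, apply Lemma~\ref{lem:annulus} in $D\setminus\gamma_z$ to the annulus about $z$ with radii $r_je^{g_j}$ and $r_je^{2g_j}$. The failure probabilities add up to at most $C\sum_je^{-cg_j}\le1/2$ if $K$ is large. Suppose that there is no failure and that $|w-z|>r_je^{2g_j}$. The path from $w$ to $\gamma_z\cup\partial D$ then avoids $B(z,r_je^{g_j})$. If it ends on $\gamma_z$, then by $\kR(z)$ it ends at a point which $\gamma_z$ visits before hitting $B(z,r_j)$. In either case $\gamma_w$ avoids $B(z,r_j)$, so $\kI(z)$ holds.
\end{proof}

From now on $K$ and $y_1$ are fixed, and constants may depend on them.

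\begin{lem}\label{lem:second}
For every $z\in\Lambda$, we have $\sum_{w\in\Lambda}\pp[\kG(z)\cap\kG(w)]\le Ce^{-2n}$.
\end{lem}
\begin{proof}
Given $w$, let $j$ be the least index in $[1,n-1]$ with $|z-w|>r_je^{2g_j}$. Only boundedly many $w$ have no such index, and they contribute at most $Ce^{-2n}$. The number of $w$ with a given index $j$ is at most
\begin{equation}\label{eq:count}
C\exp\bigl(2(n-j)+4d_j^{1/8}\bigr).
\end{equation}

On $\kI(w)$, the branch $\gamma_z$ avoids $B(w,r_j)$. Condition on such a $\gamma_z$, and then on $\gamma_w$ up to the first vertex at or after its first visit to $B(w,r_j)$. By Wilson's algorithm and the Markov property, the rest of $\gamma_w$ is the path of a configuration. This configuration has $\ell=\ln r_j+O(1)$, and its initial twist is bounded by Lemma~\ref{lem:twist}.

The conditioning determines $x=Y_j^w-b_n1_{\{j\ge n/2\}}$, and $\kH(w)$ requires that $x\ge d_j^{1/4}-y_1$. Apply Lemma~\ref{lem:onepoint} to the discs $B(w,r_{j+1}),\dots,B(w,r_n)$, with
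$$k=n-j,\qquad y=x+C,\qquad h=b_n1_{\{j<n/2\}}-x+C.$$
If $j<n/2$, then $k^{-3/2}e^{\lambda b_n}\le C$. So for every $j$, the conditional probability of $\kH(w)$ is at most
$$C(x+C)e^{-\lambda x-2(n-j)}\le C\exp\bigl(-2(n-j)-d_j^{1/4}\bigr).$$
The event $\kH(z)$ depends only on $\gamma_z$. Using \eqref{eq:count}, we find that the points $w$ with an index contribute at most
$$C\,\pp[\kH(z)]\sum_{j=1}^{n-1}\exp\bigl(4d_j^{1/8}-d_j^{1/4}\bigr)\le Ce^{-2n}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
The size of $\Lambda$ is comparable to $e^{2n}$. By Lemmas \ref{lem:first} and \ref{lem:second}, the number of $z\in\Lambda$ for which $\kG(z)$ holds has mean at least $c$ and second moment at most $C$. With Lemma~\ref{lem:top}~(ii), this gives absolute constants $p_0,C>0$ such that
\begin{equation}\label{eq:trial}
\pp\Bigl[\max_{z\in\Lambda}W(z)\ge m_\rho-C\Bigr]\ge p_0
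\end{equation}
for all large $\rho$.

Take $r=2\rho$ and $x=x_0$ in Lemma~\ref{lem:annulus}, and fix $M$ so large that the failure probability is at most $p_0/2$. Run Wilson's algorithm from the stacks, first on the list in that lemma and then on $\Lambda$. The walks from $\Lambda$ cannot pass the list. So with probability at least $p_0/2$, all these walks stay in $B(x_0,2M^2\rho)$ and the event in \eqref{eq:trial} occurs. Call this a success at $x_0$. It depends only on the stacks in $B(x_0,2M^2\rho)$.

Choose $q$ with $(1-p_0/2)^q\le\epsilon$, and let $\rho=N/(10qM^2)$. There are $q$ points at distance $2\rho$ from $\partial D$ whose discs of radius $2M^2\rho$ are disjoint. Successes at these points are independent, and they all concern the same tree, since the tree does not depend on the order of the algorithm. Thus $\max W\ge m_\rho-C$ with probability at least $1-\epsilon$. As $m_N-m_\rho$ is bounded in terms of $\epsilon$, the proposition follows.
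\end{proof}

\section{Application to domino tilings}\label{sec:apps}

Place a square cell of side $1/2$ at each point of $\frac12\Z^2\cap D$, and remove one corner cell. This is the odd board of Theorem~\ref{thm:domino}, and we call it $P_N$. Temperley's bijection \cite{KPW} matches its tilings with the wired spanning trees of $D$. The domino which covers the cell at a vertex $z$ also covers the midpoint of the edge of $\gamma_z$ at $z$. The relation between heights and windings is due to Kenyon, Propp and Wilson \cite{KPW} (see also \cite{BLR}), and we recall the argument in the form we need.

\begin{prop}\label{prop:height}
For a sign which depends only on the coloring, the height at each corner of the cell at $z$ is $\pm\frac2\pi W(z)+O(1)$, uniformly in $N$, $z$ and the tiling.
\end{prop}
\begin{proof}
The dominoes along $\gamma_z$ form a chain from the boundary of the board to $z$. Follow one side of this chain. It is never crossed by a domino, so each edge changes the height by $\pm1$, according to the color of the adjacent cell of the chain. On straight stretches the signs alternate. Turns occur only at the cells of vertices, which all have the same color. At a turn, that cell contributes two edges or none, according to the direction of the turn, instead of one. Heights on the boundary of the board are bounded. So the height at $z$ is $\pm\frac2\pi$ times the total turning angle of $\gamma_z$, up to $O(1)$.

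Since $\gamma_z$ is simple, the chord $\gamma_z(t)-\gamma_z(s)$ has a continuous argument on the triangle $s<t$. Comparing the three sides of the triangle shows that the total turning is the sum of the windings of $\gamma_z$ about its two ends. The winding about the end on $\partial D$ is at most $\pi$ in absolute value, because $D$ is convex. The other winding is $W(z)$.
\end{proof}

By reflection, $\max W$ and $\max(-W)$ have the same law. Every corner of a cell is within bounded distance of a vertex, and the height changes by at most $3$ along an edge. Theorem~\ref{thm:main} therefore shows that the maximal height on $P_N$ is tight around $\frac2\pi m_N$. This is the second assertion of Theorem~\ref{thm:domino}.

\section{Extensions to other boards and domains}\label{sec:ext}

Temperley's bijection does not apply directly to the $2N\times2N$ board, but we can compare this board with $P_N$. Normalize all height functions to agree modulo $4$. Then the uniform law on height functions with given boundary values is stochastically increasing in those values \cite{CEP}.

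Place $P_N$ inside the even board. The heights outside $P_N$ and on its boundary are $O(1)$, since these points lie within two cells of the boundary of the board. Given these heights, the height function on $P_N$ is a uniform extension of them. It thus lies, in the stochastic order, between $h-C$ and $h+C$, where $h$ comes from a uniform tiling of $P_N$ and $C$ is a fixed multiple of $4$. The maximum is an increasing function of the heights, so this completes the proof of Theorem~\ref{thm:domino}. The same comparison carries over Proposition~\ref{prop:upper}: on either board, for $y\ge0$,
$$\pp\Bigl[\max h_N\ge\frac2\pi m_N+y\Bigr]\le C(1+y)e^{-\pi y/\sqrt2}.$$

The proof of Theorem~\ref{thm:main} uses little about the square. Lemmas \ref{lem:twist} and \ref{lem:top} need $\partial D$ to be a Jordan curve whose arcs wind boundedly about points of $D$. Section~\ref{sec:upper} needs the diameter to be at most $2N$. Section~\ref{sec:lower} needs $q$ well-separated points at distance $2\rho$ from $\partial D$, with $\rho/N$ depending only on $q$. If $D$ contains a disc of radius $cN$, we find these by moving out of the disc along $q$ parallel lines. So the theorem holds, with the same $m_N$, for every sequence of grid domains which has these three properties uniformly. The first holds, for example, if the boundary is a simple closed path made of boundedly many monotone staircases.

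We have not proved convergence in law. The heights are integers, so one should expect the limit to depend on the fractional part of the centering. The main input needed on another planar lattice is Theorem~\ref{thm:lsw} with a polynomial rate, and we expect the argument to adapt whenever this is available.

\end{document}
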